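\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}
\def\m{\mathfrak m}
\def\kb{\overline k}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\def\NN{\mathcal N}
\def\GG{\mathcal G}
\def\KK{\mathcal K}
\def\DD{\mathcal D}
\def\eps{\varepsilon}
\def\gr{\operatorname{gr}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Proj{\operatorname{Proj}}
\def\Spec{\operatorname{Spec}}
\def\edim{\operatorname{edim}}
\def\ge{\geqslant}
\def\le{\leqslant}
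\begin{document}
\title[Rings of finite Ulrich type]{Cohen--Macaulay local rings of finite Ulrich type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $R$ be a complete non-Gorenstein Cohen--Macaulay local ring with minimal multiplicity and dimension at least three. We prove that $R$ has only finitely many indecomposable Ulrich modules if and only if its projectivized tangent cone is geometrically the cubic scroll or the Veronese surface. Nothing is assumed about the characteristic or the residue field. We deduce that every complete Cohen--Macaulay local ring of finite Cohen--Macaulay type and dimension at least four is a hypersurface. We also decide finiteness for the complex rational surface singularities with reduced fundamental cycle, which answers two questions of Kobayashi and Takahashi.
\end{abstract}
\maketitle

\section*{Introduction}

A maximal Cohen--Macaulay module is called {\em Ulrich} if its minimal number of generators equals its multiplicity. A Cohen--Macaulay local ring need not have a nonzero Ulrich module \cite{IMWZ}, but a ring with minimal multiplicity always has one \cite{BHU}, and the next problem is to count them. We say that a ring has {\em finite Ulrich type} (resp.\ {\em finite Cohen--Macaulay type}) if it has only finitely many indecomposable Ulrich (resp.\ maximal Cohen--Macaulay) modules up to isomorphism. Cuong asked whether all non-Gorenstein rings with minimal multiplicity have finite Ulrich type \cite[Question 1.2]{KT}. Kobayashi and Takahashi \cite{KT} found counterexamples among nonrational surface singularities. This paper is concerned with determining the rings for which the answer is affirmative.

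Our main result does so in all dimensions at least three. Call a local ring $(R,\m,k)$ {\em exceptional} if the graded ring $\gr_\m R\otimes_k\kb$ is isomorphic to one of
$$
\kb[x_1,\dots,x_5]\Big/I_2\begin{pmatrix}x_1&x_2&x_4\\x_2&x_3&x_5\end{pmatrix},\qquad
\kb[x_1,\dots,x_6]\Big/I_2\begin{pmatrix}x_1&x_2&x_3\\x_2&x_4&x_5\\x_3&x_5&x_6\end{pmatrix}.
$$
These are the coordinate rings of the cubic scroll and the Veronese surface. Both have dimension three.

\begin{thmm}\label{A}
Let $(R,\m,k)$ be a complete non-Gorenstein Cohen--Macaulay local ring of dimension at least three, having minimal multiplicity $e$. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $R$ has finite Ulrich type.
\item $R$ has finite Cohen--Macaulay type.
\item $R$ is exceptional.
\end{enumerate}
If these conditions fail and $k$ is infinite, then $R$ has at least $|k|$ nonisomorphic Ulrich modules of multiplicity $2e(e-2)$.
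\end{thmm}

Next, we apply this to the classification of rings of finite Cohen--Macaulay type. The Gorenstein ones are hypersurfaces \cite{He}, and over $\C$ they are the simple singularities \cite{BGS,Kn}. Auslander and Reiten \cite{AR} discovered that the completions of the two rings above are non-Gorenstein examples. Whether there are others in dimension at least three is a long-standing problem; see \cite{LW}. For standard graded rings it was solved by Eisenbud and Herzog \cite{EH}, and their theorem has been extended to graded countable type \cite{St} and to a trichotomy for reduced graded rings \cite{FP}. The local problem does not reduce to the graded one, since a module over the tangent cone need not lift. We solve it for arbitrary complete rings, including those of positive or mixed characteristic and those with finite or imperfect residue field.

\begin{thmm}\label{B}
Let $(R,\m,k)$ be a complete Cohen--Macaulay local ring of dimension at least three which is not a hypersurface. Then $R$ has finite Cohen--Macaulay type if and only if it is exceptional. If $k$ is uncountable, this is also equivalent to having only countably many indecomposable maximal Cohen--Macaulay modules.
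\end{thmm}

Finally, we turn to dimension two, where the two finiteness conditions differ. Kobayashi and Takahashi asked whether every rational surface singularity has finite Ulrich type, and whether finite Ulrich type follows from having only finitely many indecomposable syzygies of maximal Cohen--Macaulay modules \cite[Questions 1.10 and 1.11]{KT}. Consider a rational surface singularity whose fundamental cycle $Z$ on the minimal resolution is reduced. Suppose that the dual graph is a star, and let $E_1,\dots,E_s$ be the curves of an arm, numbered from the center outward. Let $s_1<\dots<s_r=s$ be the indices $i$ with $Z\cdot E_i<0$, and put $s_0=0$. We call $\prod_{a=1}^r(s_a-s_{a-1}+1)$ the {\em order} of the arm.

\begin{thmm}\label{C}
Let $R$ be a complete rational surface singularity over $\C$ with reduced fundamental cycle. Then $R$ has finite Ulrich type if and only if its dual graph is a chain, or a star with three arms whose orders satisfy $\frac1{N_1}+\frac1{N_2}+\frac1{N_3}>1$. In particular, both questions above have negative answers.
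\end{thmm}

The chains correspond to the cyclic quotient singularities, whose Ulrich modules were determined by Nakajima and Yoshida \cite{NY}. Surfaces with nonreduced fundamental cycle are not treated here.

The paper is arranged as follows. In Section \ref{gen} we build a family of Ulrich modules out of the canonical module. In Section \ref{high} we show that this family has many nonisomorphic members unless the ring is exceptional, and prove Theorem \ref{A}. Section \ref{app} contains the proof of Theorem \ref{B}, and Section \ref{two} that of Theorem \ref{C}.

\section*{Convention}

In what follows, $(R,\m,k)$ is a Cohen--Macaulay local ring of dimension $d$ and multiplicity $e$. Modules are finitely generated, and ``Cohen--Macaulay module'' means maximal Cohen--Macaulay module. We write $\gr$ for $\gr_\m$, $\Omega$ for the syzygy, and $\mu$ for the minimal number of generators. The ring $R$ has {\em minimal multiplicity} if $e=\edim R-d+1$, and is a {\em hypersurface} if $\edim R\le d+1$. A ring of finite Ulrich (resp.\ Cohen--Macaulay) type has only finitely many Ulrich (resp.\ Cohen--Macaulay) modules of each multiplicity. We often use the following fact, which is seen by induction on $N$.
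\begin{itemize}
\item[$(*)$] If $k$ is infinite, then $k^N$ is not covered by fewer than $|k|$ proper closed subsets of $\kb^N$.
\end{itemize}

\section{Ulrich modules arising from the canonical module}\label{gen}

In this section we assume that $k$ is infinite, and that $R$ is non-Gorenstein, has minimal multiplicity and admits a canonical module $\omega$. Then $t:=\mu(\omega)=e-1\ge2$. Fix a parameter ideal $Q$ with $\m^2=Q\m$. Put $A=\gr R$, $W=\gr\omega$ and $V=W_0$. Let $P\subseteq A$ be the polynomial ring generated by the initial forms of a minimal generating set of $Q$.

\begin{lem}\label{gr}
\begin{enumerate}[\rm(1)]
\item For each Cohen--Macaulay $R$-module $M$, the module $\gr M$ is free over $P$, and $\gr M\otimes_Pk=\gr(M/QM)$.
\item One has $W\cong\omega_A(d-1)$, where $\omega_A$ is the graded canonical module of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $QM\cap\m^{i+1}M=Q\m^iM$ for all $i\ge0$, so the criterion of Valabrega and Valla \cite{VV} applies.

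(2) The Hilbert series of $A\otimes_Pk$ and $W\otimes_Pk$ are $1+ts$ and $t+s$. Since $\m^2$ kills $\omega/Q\omega$, the module $W\otimes_Pk$ has simple socle, and hence it is the injective hull of $k$ over $A\otimes_Pk$. Thus $W$ is a canonical module of $A$. The shift is as stated because the $a$-invariant of $A$ is $1-d$.
\end{proof}

Let a bar denote $-\otimes_k\kb$. Put $X=\Proj\overline A$ and $n=\dim X=d-1$; this scheme may be reducible and nonreduced. Let $\LL=\omega_X(n)$ be the sheaf associated with $\overline W$. It is generated by $\overline V$.

\begin{dfn}
Let $x\in\overline A_1$ and $0\ne\lambda\in\overline V$, and choose a basis $w_1,\dots,w_t$ of $\overline V$ with $w_1=\lambda$. We denote by $\NN(x,\lambda)$ the middle homology of the complex
\begin{equation}\label{monad}
\begin{gathered}
\OO_X(-1)\xrightarrow{\ \alpha\ }\OO_X^{\oplus t}\oplus\LL(-1)^{\oplus t}\xrightarrow{\ \beta\ }\LL,\\
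\alpha(1)=(-x,0,\dots,0;\,w_1,\dots,w_t),\qquad\beta(a;u)=\textstyle\sum_ja_jw_j+xu_1.
\end{gathered}
\end{equation}
Writing the middle term as $(\overline V\otimes\OO_X)\oplus(\overline V{}^*\otimes\LL(-1))$, one sees that the complex does not depend on $w_2,\dots,w_t$.
\end{dfn}

This complex is a monad in the sense of Horrocks \cite{Ho}. Its virtue is that it always lifts to $R$. The lift is an extension of $\Hom_R(\Omega\omega,\omega)$ by $\Omega\omega$ whose class is a multiple of $x$, so the next result is in the spirit of \cite[Proposition 2.3]{KT}.

\begin{prop}\label{lift}
For $x\in A_1$ and $0\ne\lambda\in V$, there is an Ulrich $R$-module $M$ of multiplicity $2e(e-2)$ such that the sheaf associated with $\overline{\gr M}$ is $\NN(x,\lambda)(1)$.
\end{prop}

\begin{proof}
Choose the basis $w_1,\dots,w_t$ in $V$. Lift it to $\omega$, and lift $x$ to $\m$. The formulas in \eqref{monad} define a complex $R\to R^{\oplus t}\oplus\omega^{\oplus t}\to\omega$; let $M$ be its middle homology. Filter the three terms by $\m^{i-1}$, $(\m^i)^{\oplus t}\oplus(\m^{i-1}\omega)^{\oplus t}$ and $\m^i\omega$. The associated graded complex
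$$
A(-1)\longrightarrow A^{\oplus t}\oplus W(-1)^{\oplus t}\longrightarrow W
$$
consists of free $P$-modules. The second map is surjective. The first is injective modulo $P_+$, because $W\otimes_Pk$ is faithful over $A\otimes_Pk$. So both maps split over $P$. The homology $N$ is therefore $P$-free, and the Hilbert series of $N\otimes_Pk$ is
$$
t(1+ts)+ts(t+s)-s(1+ts)-(t+s)=2(t^2-1)s=2e(e-2)s.
$$
Both maps of the filtered complex are strict, so the induced filtration $F$ of $M$ has associated graded module $N$. As $N$ is generated over $P$ in degree one, we get $F^1M=M$ and $F^{i+1}M=QF^iM+F^{i+2}M$ for $i\ge1$. The filtration is $\m$-stable, whence $F^{i+1}M=QF^iM$. It follows that $\m M=QM$ and $\gr M=N(1)$. Since $N$ is $P$-free, $M$ is Cohen--Macaulay, and it is Ulrich of the asserted multiplicity.
\end{proof}

Consequently, if $R$ has fewer than $|k|$ Ulrich modules of multiplicity $2e(e-2)$, then the following holds.
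\begin{itemize}
\item[(F)] The sheaves $\NN(x,\lambda)$ with $x\in A_1$ and $0\ne\lambda\in V$ fall into fewer than $|k|$ isomorphism classes.
\end{itemize}
Here is a first consequence of this condition.

\begin{prop}\label{gor}
If {\rm(F)} holds, then $\LL$ is invertible outside a finite set.
\end{prop}

\begin{proof}
Let $p\in X$ be a closed point, and put $\rho=\mu(\LL_p)$ and $\NN=\NN(x,\lambda)$. If $x(p)\ne0$, then cancelling the two unit entries in \eqref{monad} gives $\NN_p\cong\OO_p^{\oplus t-1}\oplus\LL_p^{\oplus t-1}$. If $\LL_p$ is free, then $\NN_p$ is free of rank $2t-2$. In both cases $\mu(\NN_p)=(t-1)(1+\rho)$. Suppose that $x(p)=0$ and that $\LL_p$ is not free. Then $\beta$ induces zero on $\Tor_1(-,\kb)$, and so
$$
\mu(\NN_p)\ge\mu(\ker\beta_p)-1=\dim\Tor_1(\LL_p,\kb)+t+t\rho-\rho-1>(t-1)(1+\rho).
$$
Let $\Sigma$ be the closed set where $\LL$ is not invertible. We have shown that the isomorphism class of $\NN$ determines $\Sigma\cap\{x=0\}$. If $\dim\Sigma>0$, this set is nonempty for every $x$. Then, for fixed $\lambda$, the elements $x$ giving one isomorphism class all vanish at a common point. By $(*)$ this contradicts (F).
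\end{proof}

\section{The case of dimension at least three}\label{high}

In this section we prove Theorem \ref{A}. Up to Theorem \ref{main} we keep the assumptions and notation of Section \ref{gen}, and suppose that $n\ge2$. The plan is to show that (F) forces $\LL^{-1}(1)$ to have many sections on some component of $X$, whereas a curve section allows at most three.

A section of a vector bundle on a smooth variety has a well-defined differential at each point where it vanishes. The following elementary lemma will be our source of sections.

\begin{lem}\label{der}
Let $\mathcal E$ be a vector bundle on a smooth variety $S$ over $\kb$, and let $H$ be a finite-dimensional space of sections. There is a dense open set $U\subseteq S$ such that, whenever $p\in U$, $v\in T_pS$ and $\sigma\in H$ vanishes at $p$, there exists $g\in H$ with $g(p)=\partial_v\sigma$.
\end{lem}

\begin{proof}
Let $U$ be the set where $H\otimes\OO_S\to\mathcal E$ has maximal rank. The kernel is a subbundle over $U$. Let $g_1,\dots,g_m$ be a basis of $H$. Then there are functions $f_i$ near $p$ with $\sum f_i(p)g_i=\sigma$ in $H$ and $\sum f_ig_i=0$ in $\mathcal E$. Differentiating the last equation gives $\partial_v\sigma=-\sum(\partial_vf_i)\,g_i(p)$.
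\end{proof}

For an irreducible component $S$ of $X$ with the reduced structure, let $S^\circ$ be the set of smooth points of $S$ at which $\LL$ is an invertible $\OO_X$-module. Put $\MM=(\LL|_{S^\circ})^{-1}(1)$.

\begin{lem}\label{comp}
Suppose that $\LL$ is invertible outside a finite set. Then some component $S$ has the following properties.
\begin{enumerate}[\rm(1)]
\item The set $S\setminus S^\circ$ has codimension at least two in $S$.
\item There exist $p\in S^\circ$ and $\lambda\in\overline V$ with $\lambda(p)=0$ and $d\lambda(p)\ne0$ on $S^\circ$.
\item One has $h^0(S^\circ,\MM)\le3$, and equality implies that $X$ is integral.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be the intersection of $X$ with $n-1$ general hyperplanes. Then $\LL$ is invertible along $C$, and Lemma \ref{gr} gives
$$
H^0(\OO_C)=\kb,\qquad H^1(\OO_C)=0,\qquad\LL|_C=\omega_C(1),\qquad H^0(\LL|_C)=\overline V.
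$$
For each component $S$, the successive hyperplane sections $S=S_n\supset\dots\supset S_1$ are integral by Bertini's theorem. As $\OO_{S_1}$ is a quotient of $\OO_C$, we have $H^1(\OO_{S_1})=0$, so $S_1\cong\PP^1$. Hence $S$ is smooth along $S_1$. Thus $S_1\subseteq S^\circ$, and $S_i^\circ:=S_i\cap S^\circ$ has complement of codimension at least two in $S_i$. In particular (1) holds, and $H^0(S_i^\circ,\OO)=\kb$.

If the globally generated line bundle $\LL|_C$ had degree zero on every component of $C$, it would be trivial, contrary to $t\ge2$. Choose $S$ with $\deg\LL|_{S_1}>0$, and let $\mathcal I$ be the ideal of $S_1$ in $C$. The map $H^0(\OO_C)\to H^0(\OO_{S_1})$ is onto and $H^1(\OO_C)=0$, so $H^1(\mathcal I)=0$. As $\mathcal I\otimes\LL$ is a quotient of $\mathcal I^{\oplus t}$, we get $H^1(\mathcal I\otimes\LL)=0$. So $\overline V$ maps onto $H^0(\LL|_{S_1})$, and (2) follows.

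For each $i$, two elements of $\overline V$ stay linearly independent on $S_i^\circ$. Their products with a section of $\LL^{-1}$ on $S_i^\circ$ are constants, so that section is zero. The exact sequences
$$
0\to\LL^{-1}|_{S_i^\circ}\to\MM|_{S_i^\circ}\to\MM|_{S_{i-1}^\circ}\to0
$$
now show that $h^0(S^\circ,\MM)\le h^0(S_1,\omega_C^{-1}|_{S_1})$.

Suppose that $C\ne S_1$ as schemes. The endomorphisms of $\omega_C$ are scalars, so no nonzero one factors through the proper quotient $\omega_C|_{S_1}$. Serre duality on $C$ gives $H^1(\omega_C|_{S_1})=0$. Hence $\deg\omega_C|_{S_1}\ge-1$ and $h^0(S^\circ,\MM)\le2$. Suppose that $C=S_1$. Then $h^0(S^\circ,\MM)\le3$. Moreover $X$ is regular along the connected curve $C$, which meets every component of $X$. So $X$ is irreducible and generically reduced. Being Cohen--Macaulay, it is integral.
\end{proof}

The next proposition is the key step.

\begin{prop}\label{imm}
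Assume {\rm(F)}, and let $S$ be as in Lemma \ref{comp}. At a general point $p\in S^\circ$, the differentials of the sections of $\MM$ vanishing at $p$ span the cotangent space.
\end{prop}

\begin{proof}
Let $\DD_p\subseteq T_p^*S$ be the span in question. These spaces form a subbundle over a dense open set $U_0\subseteq S^\circ$. Suppose that it is a proper subbundle.

The set
$$
I=\{(p,x,\lambda)\in S^\circ\times\overline A_1\times\overline V\mid x(p)=\lambda(p)=0\}
$$
is a vector bundle over $S^\circ$, so it is irreducible. Let $I_0\subseteq I$ be the open set where $p\in U_0$, the covectors $dx(p),d\lambda(p)$ are linearly independent, and $dx(p)\notin\DD_p$. It is nonempty by Lemma \ref{comp}(2), because $\OO_S(1)$ is very ample and $n\ge2$. The projection $I_0\to\overline A_1\times\overline V$ is smooth, and hence open.

Each $\NN=\NN(x,\lambda)|_{S^\circ}$ is a vector bundle, and is the homology of the restriction of \eqref{monad}. The space $\Hom(\NN,\OO_{S^\circ})$ is finite-dimensional by Lemma \ref{comp}(1). Let $U_\NN$ be the open set which Lemma \ref{der} provides for this space. By (F), the $k$-rational pairs $(x,\lambda)$ give fewer than $|k|$ such sets. For each of them, the part of $I_0$ lying over it has dense open image in $\overline A_1\times\overline V$. By $(*)$ some $k$-rational pair $(x,\lambda)$ lies in all these images. Thus we find $(p,x,\lambda)\in I_0$ such that $p\in U_\NN$ for $\NN=\NN(x,\lambda)|_{S^\circ}$.

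Choose the basis of $\overline V$ so that $w_1=\lambda$, $w_2(p)\ne0$, and $w_j(p)=0$ for all $j\ne2$. The coordinate $a_2$ vanishes on the image of $\alpha$, and the second summand $\LL(-1)$ lies in the kernel of $\beta$. They give maps
$$
\LL(-1)\xrightarrow{\ \tau\ }\NN\xrightarrow{\ \sigma\ }\OO
$$
defined on all of $S^\circ$. Trivialize $\OO(1)$ and $\LL$ near $p$ so that $w_2=1$. Use $\alpha$ to normalize $u_2=0$, and solve $\beta=0$ for $a_2$. Then $(a_j,u_j)_{j\ne2}$ are coordinates on $\NN$, in which
$$
\sigma=-\sum_{j\ne2}w_ja_j-xu_1,\qquad\quad\tau(1):\quad a_1=x,\quad a_j=0\ \ (j\ge3),\quad u_j=-w_j\ \ (j\ne2).
$$
Both $\sigma$ and $\tau$ vanish at $p$. Take $v\in T_pS$ with $\partial_v\lambda=-1$ and $\partial_vx=0$. Lemma \ref{der} yields a global map $g:\NN\to\OO_{S^\circ}$ with $g(p)=\partial_v\sigma$. The composite $g\tau$ is a section of $\MM$ vanishing at $p$, and
$$
d(g\tau)(p)=g(p)\circ d\tau(p)=-(\partial_v\lambda)\,dx(p)+(\partial_vx)\,d\lambda(p)=dx(p).
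$$
This contradicts $dx(p)\notin\DD_p$.
\end{proof}

We can now prove the main result of this section. Completeness is not needed for it.

\begin{thm}\label{main}
Suppose that $d\ge3$ and $k$ is infinite, and that $R$ is non-Gorenstein, has minimal multiplicity and admits a canonical module. If $R$ has fewer than $|k|$ nonisomorphic Ulrich modules of multiplicity $2e(e-2)$, then $R$ is exceptional.
\end{thm}

\begin{proof}
Condition (F) holds by Proposition \ref{lift}. In view of Proposition \ref{gor}, we may choose $S$ as in Lemma \ref{comp}. By Proposition \ref{imm}, at least $n$ independent sections of $\MM$ vanish at a general point, and some section does not. Hence $n+1\le h^0(S^\circ,\MM)\le3$. So $n=2$, and $X$ is an integral nondegenerate surface of degree $e\ge3$ in $\PP^{e+1}$. By del Pezzo's theorem \cite{EHa}, it is the Veronese surface or a rational normal scroll $S(a,b)$ with $0\le a\le b$ and $a+b=e$.

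On the smooth locus of a scroll, with hyperplane class $H$ and ruling $F$, we have $\LL=\OO((e-2)F)$ and $\MM=\OO(H-(e-2)F)$. If $a=0$, then $H\sim eF$ and $\MM=\OO(2F)$. Its three sections come from $\PP^1$, which contradicts Proposition \ref{imm}. If $a>0$, then
$$
3=h^0(\MM)=h^0(\OO_{\PP^1}(2-b))+h^0(\OO_{\PP^1}(2-a)).
$$
This forces $(a,b)=(1,2)$.
\end{proof}

The converse rests on the graded results of Auslander and Reiten.

\begin{prop}\label{conv}
Every exceptional local ring has finite Cohen--Macaulay type.
\end{prop}

\begin{proof}
There is a flat local homomorphism $R\to R'$ with $R'$ complete and $R'/\m R'=\kb$. Finite Cohen--Macaulay type descends along it \cite[Theorem 1.6]{W}. So we may assume that $R$ is complete and $k=\kb$. The ring $R$ has minimal multiplicity. By Lemma \ref{gr}, for each Cohen--Macaulay $R$-module $M$ the $A$-module $\gr M$ is Cohen--Macaulay, and it is generated in degree zero. We list the vector bundles on $X$ given by the indecomposable $A$-modules of this kind.

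If $X$ is the Veronese surface $\PP^2$, then the module $H^1_*$ of such a bundle lives in odd degrees, so it is a sum of copies of $k$. By Horrocks' theorem \cite{Ho}, the list is $\OO_{\PP^2}$, $\OO_{\PP^2}(1)$ and $\Omega^1_{\PP^2}(3)$. If $X$ is the cubic scroll, the list consists of $\OO$, $\OO(F)$, $\OO(2F)$, $\OO(H-F)$ and the nonsplit extension of $\OO(2F)$ by $\OO(H-F)$; see \cite{AR} and also \cite{FP}.

For $\GG,\GG'$ in the same list and $j>0$ we have $H^1(\GG^\vee\otimes\GG'\otimes\OO_X(j))=0$. On $\PP^2$ this follows from the Euler sequence. On the scroll, the sheaf is filtered by line bundles $\OO(a(H-F)+bF)$ with $a\ge0$ and $b\ge-1$, and these have the cohomology of $\operatorname{Sym}^a(\OO\oplus\OO(1))(b)$ on $\PP^1$. Therefore
$$
\Ext_A^1(\gr M,\gr M')_j=0\qquad(j>0)
$$
for all Cohen--Macaulay $R$-modules $M,M'$.

Take a filtered free resolution $L$ of $M$ whose associated graded complex resolves $\gr M$. Then $\Hom_R(L,M')$ is a complete filtered complex, and its associated graded complex computes $\Ext_A(\gr M,\gr M')$. By the above vanishing, successive approximation lifts each degree zero map $\gr M\to\gr M'$ to a map $M\to M'$. Hence $\gr M$ determines $M$. If $M$ is indecomposable, then so is $\gr M$, because $\End_A(\gr M)_0$ is a quotient of the local ring $\End_R(M)$. Thus $R$ has at most five indecomposable Cohen--Macaulay modules.
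\end{proof}

Finite residue fields are handled by a standard ascent argument; compare \cite{W}.

\begin{lem}\label{asc}
Let $R$ be complete, and let $R'$ be its strict henselization. If $R$ has finite Ulrich (resp.\ Cohen--Macaulay) type, then so does $R'$.
\end{lem}

\begin{proof}
Each Ulrich $R'$-module has the form $R'\otimes_{R_1}M$, where $R_1$ is a finite \'etale local $R$-algebra and $M$ is an Ulrich $R_1$-module. Then $M$ is Ulrich over $R$, and by separability it is a direct summand of $R_1\otimes_RM$. So the given module is a summand of $R'\otimes_RM$. Now apply the Krull--Schmidt theorem over the henselian ring $R'$. The same argument works for Cohen--Macaulay modules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The implication (3) $\Rightarrow$ (2) is Proposition \ref{conv}, and (2) $\Rightarrow$ (1) is trivial. For (1) $\Rightarrow$ (3), apply Theorem \ref{main} to the strict henselization, using Lemma \ref{asc}. The last assertion is Theorem \ref{main} for $R$ itself.
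\end{proof}

\section{Application to finite Cohen--Macaulay type}\label{app}

In this section we deduce Theorem \ref{B}. The missing step is that finite Cohen--Macaulay type forces minimal multiplicity. Eisenbud and Herzog \cite{EH} obtained this for graded rings and conjectured it for local rings.

\begin{prop}\label{mm}
Suppose that $d\ge2$ and $k$ is infinite. If $R$ has fewer than $|k|$ nonisomorphic Cohen--Macaulay modules of each multiplicity, then $R$ has minimal multiplicity.
\end{prop}

\begin{proof}
Put $n=d-1$. For a module $M$, let $\mathfrak a(M)$ be the annihilator of $\Ext_R^1(M,\Omega M)$. Multiplication on $M$ by an element of $\mathfrak a(M)$ factors through a free module. Consider the Cohen--Macaulay modules $M$ of multiplicity at most $e^2\beta_{n-1}(k)$, where $\beta_i$ denotes the Betti number. If $\m\not\subseteq\mathfrak a(M)$, then the image of $\mathfrak a(M)$ in $\m/\m^2$ is a proper subspace. By $(*)$ we can choose $y_1,\dots,y_n,x\in\m$ as follows.
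\begin{enumerate}[(i)]
\item For each such $M$, if $y_1\in\mathfrak a(M)$, then $\m\subseteq\mathfrak a(M)$.
\item The linear forms $y_1,\dots,y_n$ are a regular sequence on the structure sheaf of $\Proj(\gr R)$, and $x$ vanishes at none of their finitely many common zeros.
\end{enumerate}
Then $(x,\boldsymbol y)$ is a minimal reduction of $\m$. Put
$$
R_1=R/(\boldsymbol y),\qquad T=R[\m/x],\qquad\eta_i=y_i/x\in T,\qquad B=T/(\boldsymbol\eta).
$$
On the blow-up of $\m$, the zero scheme of the sections $y_i$ of $\OO(1)$ is proper over $R$. Its closed fiber is finite and lies in $\Spec T$. Hence it is finite over $R$ and equals $\Spec B$. By (ii), the sequence $x,\boldsymbol\eta$ is regular on $T$ at each maximal ideal of $B$. So the Koszul complex $K(\boldsymbol\eta;T)$ resolves $B$, and $x$ is $B$-regular. We have $R_1\subseteq B\subseteq(R_1)_x$ and $\m B=xB$, and $B/xB$ has length $e$ over $R$.

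Let $(F,\partial)$ be the minimal $R$-free resolution of $B$, and put $M=\Omega^nB=\operatorname{coker}\partial_{n+1}$. This is a Cohen--Macaulay submodule of $F_{n-1}$, and $\beta_{n-1}(B)\le\beta_{n-1}(B/xB)\le e\beta_{n-1}(k)$. Since $y_1$ kills $\Ext_R^1(M,\Omega M)=\Ext_R^{n+1}(B,\Omega M)$, condition (i) gives $x\in\mathfrak a(M)$. Lift $R_1\to B$ to a chain map $\iota:K(\boldsymbol y;R)\to F$, and let $\kappa\in M$ be the image of the generator of $K_n$. We establish two properties of $\kappa$.

First, there is an $R$-linear map $\phi:M\to B$ with $\phi(\kappa)=1$. The entries of $\partial$ lie in $xT$, so $(F\otimes_RT,\partial/x)$ is a complex of free $T$-modules. It has an augmentation to $B$, since $x$ is $B$-regular. Lift this to a chain map $\psi$ into $K(\boldsymbol\eta;T)$. The map $\iota$ induces a chain map $K(\boldsymbol\eta;T)\to(F\otimes_RT,\partial/x)$, and its composite with $\psi$ is homotopic to the identity. Hence $\psi_n\iota_n\equiv1$ modulo $(\boldsymbol\eta)$. As $K_{n+1}=0$, we have $\psi_n\partial_{n+1}=0$, so $\psi_n$ induces the desired map $\phi$.

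Second, for each $h:M\to R$, the image of $h(\kappa)$ in $R_1$ lies in the conductor $\mathfrak c=R_1:B$. Indeed, $h$ defines a class in $\Ext_R^n(B,R)$ whose image in $\Ext_R^n(R_1,R)=R_1$ is $h(\kappa)$. The map between these Ext modules is identified with evaluation at $1$, from $\Hom_{R_1}(B,R_1)$ to $R_1$, whose image is $\mathfrak c$.

Since $x\in\mathfrak a(M)$, we can write $x\kappa=\sum h_j(\kappa)m_j$ with $h_j:M\to R$ and $m_j\in M$. Applying $\phi$ gives $x\in\mathfrak cB=\mathfrak c$. Thus $xB=\m B$ is a proper ideal of $R_1$, so $xB=\m R_1$. Consequently $\m^2R_1=x\m B=x\m R_1$. Hence $\m^2\subseteq(x,\boldsymbol y)$, and $e=\edim R-d+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
An exceptional ring has finite Cohen--Macaulay type by Proposition \ref{conv}. Conversely, suppose that $R$ has finite Cohen--Macaulay type. If $k$ is finite, replace $R$ by its strict henselization, using Lemma \ref{asc}. Then $R$ has minimal multiplicity by Proposition \ref{mm}. Its type is $\edim R-d\ge2$, so it is not Gorenstein, and Theorem \ref{main} shows that it is exceptional. If $k$ is uncountable, the hypotheses of Proposition \ref{mm} and Theorem \ref{main} on the number of modules already follow from countability.
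\end{proof}

\begin{ex}
The ring $\mathbb Z_p[[x_2,\dots,x_5]]/I_2\left(\begin{smallmatrix}p&x_2&x_4\\x_2&x_3&x_5\end{smallmatrix}\right)$ has dimension at least three, and its associated graded ring is a quotient of the coordinate ring of the cubic scroll. The latter is a three-dimensional domain, so the two coincide. Thus this ring of mixed characteristic has finite Cohen--Macaulay type.
\end{ex}

\section{The case of dimension two}\label{two}

In this section we prove Theorem \ref{C}. Let $R$ be as in that theorem. Let $\pi:Y\to\Spec R$ be the minimal resolution and $Z=\sum E_i$ the fundamental cycle. By \cite{Ar}, $Z$ is a nodal tree of smooth rational curves and $\m\OO_Y=\OO_Y(-Z)$. If $b_i=-E_i^2$ and $v_i$ is the valence of the vertex $i$ of the dual graph, then $Z\cdot E_i=v_i-b_i\le0$. We call $i$ {\em null} if $Z\cdot E_i=0$. A null vertex has valence at least two.

We first translate the problem into one on vector bundles.

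\begin{lem}\label{dict}
The assignment $\GG\mapsto H^0(Y,\GG(-Z))$ is a bijection onto the isomorphism classes of Ulrich $R$-modules from those of vector bundles $\GG$ on $Y$ such that
\begin{enumerate}[\quad\rm(a)]
\item $H^0(\GG|_Z)=H^1(\GG|_Z)=0$, and
\item $\GG|_{E_i}$ is globally generated for each null vertex $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\mathcal F=\GG(-Z)$ and $M=H^0(\mathcal F)$. Assume (a) and (b). Since $H^1(\GG|_{E_i})=0$, the summands of $\GG|_{E_i}$ have degree at least $-1$. So $\mathcal F|_{E_i}$ is globally generated for all $i$, and the same holds for $\mathcal F|_Z$ because $Z$ is a tree. Hence $H^1(\mathcal F(-jZ)|_Z)=0$ for all $j\ge0$. The sections of $\mathcal F|_Z$ therefore lift, and $\mathcal F$ is globally generated. In particular $\mathcal F=\pi^*M/\text{torsion}$. Conversely, for any Cohen--Macaulay module $M$, the sheaf $\pi^*M/\text{torsion}$ is a globally generated vector bundle with module of sections $M$; see \cite{Es}.

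Global generation of $\mathcal F$ implies (b). So it suffices to show that, for globally generated $\mathcal F$, condition (a) holds if and only if $M$ is Ulrich. Generators of $\m$ give a surjection $\OO_Y^{\oplus m}\to\OO_Y(-Z)$ whose kernel $\KK$ has $H^1(\KK)=0$. Then $H^1(\KK\otimes\mathcal F)=0$, which gives $H^0(\mathcal F(-Z))=\m M$. Since globally generated sheaves have no $H^1$, we get $H^0(\mathcal F|_Z)=M/\m M$. Let $Q=(x,y)$ be a minimal reduction of $\m$. The Koszul complex $K(x,y;\OO_Y)$ has $H_0=\OO_Z$ and $H_1=\OO_Z(Z)$. Tensoring it with $\mathcal F$ and taking hypercohomology, we obtain
$$
H^0(\GG|_Z)\cong H_1(x,y;M),\qquad H^1(\GG|_Z)\cong\m M/QM.
$$
The assertion follows.
\end{proof}

Next we produce such bundles from linear algebra. A {\em system} on a finite-dimensional vector space $U$ is a family of idempotents $\eps_{ij}\in\End(U)$, indexed by the ordered pairs of adjacent vertices, such that $\eps_{ij}+\eps_{ji}=1$, and $\sum_j\eps_{ij}U=U$ for each null vertex $i$.

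\begin{lem}\label{sys}
To each system $\eps$ on $U$ one can attach an Ulrich module $M(\eps)$ of rank $\dim U$ with the following property. If $M(\eps)\cong M(\eps')$, then there are $g_i\in\operatorname{GL}(U)$ with $g_i\eps_{ij}=\eps'_{ij}g_j$ for all adjacent $i,j$.
\end{lem}

\begin{proof}
On each $E_i$ fix a coordinate $z$ for which the node $p_{ij}=E_i\cap E_j$ is finite for all $j$, and fix a further finite point $q_i$. Let $G_i$ be the sheaf of $U$-valued rational functions on $E_i$ which vanish at $\infty$ and are regular except for simple poles at the points $p_{ij}$, with residues in $\eps_{ij}U$. Its fiber at $p_{ij}$ is identified with $U$ by $s\mapsto\operatorname{Res}s+(\eps_{ji}s)(p_{ij})$. Glue along these identifications to get a vector bundle $G$ on $Z$. We have $\chi(G)=0$, since $\operatorname{rank}\eps_{ij}+\operatorname{rank}\eps_{ji}=\dim U$.

A section of $G$ is a family $s_i=\sum_jr_{ij}/(z-p_{ij})$ with $r_{ij}\in\eps_{ij}U$ such that
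$$
r_{ij}=\eps_{ij}\sum_{l\ne i}\frac{r_{jl}}{p_{ji}-p_{jl}}.
$$
Induction on the size of the branch beyond the edge from $i$ to $j$ shows that all $r_{ij}$ vanish. So $H^0(G)=H^1(G)=0$. For null $i$, the sections of $G_i$ generate it generically, and hence everywhere, as $E_i\cong\PP^1$. Since $Z$ is a curve, $G$ lifts to the formal completion of $Y$ along $Z$, and so to $Y$ by Grothendieck's existence theorem. Let $M(\eps)$ be the module which Lemma \ref{dict} attaches to one such lift. Note that $M(\eps)$ determines $G$.

As $G$ has no cohomology, for each $u\in U$ there is a unique section of $G(q_j)$ with residue $u$ at $q_j$. The same induction shows that its components on $E_j$ and on an adjacent curve $E_i$ are
$$
s_j=\frac u{z-q_j},\qquad s_i=\frac{\eps_{ij}u}{(p_{ji}-q_j)(z-p_{ij})}.
$$
Given an isomorphism $G\to G'$, let $g_i$ be its value at $q_i$. The isomorphism sends the section with residue $u$ to the section with residue $g_ju$. Evaluating at $q_i$ gives $g_i\eps_{ij}u=\eps'_{ij}g_ju$.
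\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
A chain is the graph of a cyclic quotient singularity, and quotient surface singularities have finite Cohen--Macaulay type \cite{He}. Three cases remain.

(1) {\em The graph has at least four leaves.} Choose a path $i_0,\dots,i_s$ with $s\ge0$, and four further edges, two at $i_0$ and two at $i_s$. Let $U=\C^2$, and put $\eps_{i_ai_{a+1}}=1$. On the four chosen edges, let the idempotents $\eps_{ij}$ with $i$ on the path have four distinct lines as images. On every other edge put $\eps_{ij}=1$, where $i$ is the endpoint nearer to the path. This is a system. In Lemma \ref{sys} we must have $g_{i_0}=\dots=g_{i_s}$, so $M(\eps)$ determines the cross-ratio of the four lines. Hence there are infinitely many Ulrich modules of rank two.

(2) {\em The graph is a star with three arms, and $\sum1/N_a\le1$.} Consider an arm of order $N$ with vertices $1,\dots,s$, the center being $0$. There are exactly $N$ words $c\in\{0,1\}^s$ such that $c_i\le c_{i+1}$ for every null vertex $i\ge1$. Order them lexicographically, with $1$ preceding $0$. Given a flag of $U$ with $N$ steps, some of which may be zero, split it as $U=\bigoplus_cU_c$ in this order. Let $\eps_{i-1,i}$ act on $U_c$ by $c_i$. Then the spanning condition holds at the null vertices of the arm, and $\eps_{01}U$ contains the first member of the flag.

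The flag can be recovered from $\eps$, in the manner of \cite{GP}. Put $\mathfrak F_s=\{0,U\}$, and let $\mathfrak F_{i-1}$ consist of the subspaces
$$
\eps_{i-1,i}(L)=L\cap\eps_{i-1,i}U,\qquad\eps_{i,i-1}^{-1}(L)=L+\eps_{i-1,i}U\qquad(L\in\mathfrak F_i).
$$
By descending induction, $\mathfrak F_i$ is the flag defined by the lexicographic order on $(c_{i+1},\dots,c_s)$, and the map $g_i$ of Lemma \ref{sys} carries $\mathfrak F_i$ to $\mathfrak F'_i$. In particular $\mathfrak F_0$ is the given flag.

After reordering the arms, we have $N_a\ge n_a$ for all $a$, where $(n_1,n_2,n_3)$ is one of $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. Let $U=\C^{12}$. On the $a$th arm use a flag whose first $n_a$ steps have dimension $12/n_a$. For a general triple of such flags the three first members span $U$, because $\sum12/n_a=12$; so we obtain a system. The triples form a variety of dimension
$$
\sum_a72\,(1-1/n_a)=144>143=\dim\operatorname{PGL}(U).
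$$
Thus infinitely many orbits occur, and there are infinitely many Ulrich modules of rank twelve.

(3) {\em The graph is a star with three arms, and $\sum1/N_a>1$.} Form a new graph by replacing $b_i$ with $v_i+1\le b_i$ at every vertex of an arm which is not null. The fundamental cycle is still reduced, and the null vertices are the same. An arm of order $2$, $3$ or $5$ now has weights $[2]$, $[2,2]$ or $[2,2,2,2]$, respectively, and one of order $4$ has weights $[2,2,2]$ or $[3,2]$. So the determinants of the new arms are $(2,2,m)$ for some $m$, or $(2,3,m)$ with $m\le5$. By \cite{Br}, the new graph is that of a quotient singularity $R'$. Let $Y'$ be its minimal resolution and $Z'$ its fundamental cycle.

Blow up distinct smooth points of $Z'$ so that the strict transform of $Z'$ has the original weights. A three-armed star of rational curves with central self-intersection at most $-3$ is taut \cite{La}, that is, it determines the singularity. So the formal neighborhood of this strict transform is the formal completion $\mathfrak Y$ of $Y$ along $Z$. We obtain a morphism $f:\mathfrak Y\to\mathfrak Y'$ to the completion of $Y'$ along $Z'$. It induces $Z\cong Z'$, and is an isomorphism outside a finite set $\Sigma$.

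Every vector bundle $\GG$ on $\mathfrak Y$ has the form $f^*\GG'$: trivialize $\GG$ near each point of $\Sigma$, and use these trivializations to extend $\GG|_{Z\setminus\Sigma}$ over $\mathfrak Y'$. Conditions (a) and (b) of Lemma \ref{dict} hold for $\GG'$ if and only if they hold for $f^*\GG'$. Hence $f^*$ induces an additive surjection from the isomorphism classes of Ulrich $R'$-modules onto those of Ulrich $R$-modules. Since $R'$ has finite Cohen--Macaulay type, $R$ has finite Ulrich type.

Finally, a rational surface singularity has only finitely many indecomposable syzygies of Cohen--Macaulay modules \cite[Proposition 1.7]{KT}. So the rings in (1) and (2) answer both questions of Kobayashi and Takahashi negatively.
\end{proof}

\begin{ex}
The star with central weight $3$ and three arms $[2,2]$ is a rational triple point with orders $(3,3,3)$, so it has infinitely many indecomposable Ulrich modules. The star with central weight $3$ and three arms $[b]$ has orders $(2,2,2)$, so it has finite Ulrich type for all $b\ge2$. For $b\ge3$ it is not a quotient singularity, and hence it does not have finite Cohen--Macaulay type \cite{Es}. Thus the equivalence (1) $\Leftrightarrow$ (2) of Theorem \ref{A} fails in dimension two.
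\end{ex}

We end with the case which our methods leave open.

\begin{ques}
Which rational surface singularities with nonreduced fundamental cycle have finite Ulrich type?
\end{ques}

\begin{thebibliography}{99}
\bibitem{Ar} M. Artin, On isolated rational singularities of surfaces, {\em Amer. J. Math.} {\bf88} (1966), 129--136.
\bibitem{AR} M. Auslander and I. Reiten, The Cohen--Macaulay type of Cohen--Macaulay rings, {\em Adv. Math.} {\bf73} (1989), 1--23.
\bibitem{BHU} J. P. Brennan, J. Herzog and B. Ulrich, Maximally generated Cohen--Macaulay modules, {\em Math. Scand.} {\bf61} (1987), 181--203.
\bibitem{Br} E. Brieskorn, Rationale Singularit\"aten komplexer Fl\"achen, {\em Invent. Math.} {\bf4} (1968), 336--358.
\bibitem{BGS} R.-O. Buchweitz, G.-M. Greuel and F.-O. Schreyer, Cohen--Macaulay modules on hypersurface singularities II, {\em Invent. Math.} {\bf88} (1987), 165--182.
\bibitem{EHa} D. Eisenbud and J. Harris, On varieties of minimal degree (a centennial account), {\em Proc. Sympos. Pure Math.} {\bf46} (1987), 3--13.
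\bibitem{EH} D. Eisenbud and J. Herzog, The classification of homogeneous Cohen--Macaulay rings of finite representation type, {\em Math. Ann.} {\bf280} (1988), 347--352.
\bibitem{Es} H. Esnault, Reflexive modules on quotient surface singularities, {\em J. Reine Angew. Math.} {\bf362} (1985), 63--71.
\bibitem{FP} D. Faenzi and J. Pons-Llopis, The Cohen--Macaulay representation type of projective arithmetically Cohen--Macaulay varieties, {\em \'Epijournal G\'eom. Alg\'ebrique} {\bf5} (2021), Art. 8.
\bibitem{GP} I. M. Gelfand and V. A. Ponomarev, Indecomposable representations of the Lorentz group, {\em Russian Math. Surveys} {\bf23} (1968), 1--58.
\bibitem{He} J. Herzog, Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen--Macaulay-Moduln, {\em Math. Ann.} {\bf233} (1978), 21--34.
\bibitem{Ho} G. Horrocks, Vector bundles on the punctured spectrum of a local ring, {\em Proc. London Math. Soc.} {\bf14} (1964), 689--713.
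\bibitem{IMWZ} S. B. Iyengar, L. Ma, M. E. Walker and Z. Zhuang, Non-existence of Ulrich modules over Cohen--Macaulay local rings, arXiv:2403.15566.
\bibitem{Kn} H. Kn\"orrer, Cohen--Macaulay modules on hypersurface singularities I, {\em Invent. Math.} {\bf88} (1987), 153--164.
\bibitem{KT} T. Kobayashi and R. Takahashi, Ulrich modules over Cohen--Macaulay local rings with minimal multiplicity, arXiv:1711.00652.
\bibitem{La} H. B. Laufer, Taut two-dimensional singularities, {\em Math. Ann.} {\bf205} (1973), 131--164.
\bibitem{LW} G. J. Leuschke and R. Wiegand, {\em Cohen--Macaulay representations}, Math. Surveys Monogr. {\bf181}, Amer. Math. Soc., 2012.
\bibitem{NY} Y. Nakajima and K. Yoshida, Ulrich modules over cyclic quotient surface singularities, arXiv:1504.07688.
\bibitem{St} B. Stone, Non-Gorenstein isolated singularities of graded countable Cohen--Macaulay type, arXiv:1307.6206.
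\bibitem{VV} P. Valabrega and G. Valla, Form rings and regular sequences, {\em Nagoya Math. J.} {\bf72} (1978), 93--101.
\bibitem{W} R. Wiegand, Local rings of finite Cohen--Macaulay type, {\em J. Algebra} {\bf203} (1998), 156--168.
\end{thebibliography}
\end{document}
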